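# Exact convergence rates of multivariate rational approximation for branch singularities on algebraic and transcendental hypersurfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper examines when the root-exponential convergence of Newman's theorem persists in several real variables. Starting from an integral representation on a polysector, we use the trapezoidal rule with exponentially clustered poles and resolution of singularities to prove that every continuous semialgebraic function is approximated by rational functions of degree $n$ with error $\mathcal O(e^{-c\sqrt n})$. The order is exact unless the function is arc-analytic, in which case the convergence is geometric. For products of powers of polynomials, the best constant in the exponent is determined. Furthermore, root-exponential convergence is impossible for a power singularity along a transcendental analytic hypersurface. For $|y-e^x|$, the logarithm of the error has the exact order $-n^{2/5}(\log n)^{1/5}$.

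## 1. Introduction

Eigenvalues of matrices, distances to sets and optimal values of parametric problems are typically analytic away from a curve or a surface, on which they have kinks or branch singularities. Polynomials converge slowly to such functions, and it is natural to ask whether rational functions do better. For a compact set $K\subset\mathbb R^d$, let

$$R_n(f;K)=\inf\|f-p/q\|_{C(K)},$$

where $p$ and $q$ are real polynomials of total degree at most $n$ and $q$ has no zero on $K$.

For $d=1$ the answer is classical. Newman [15] proved that $\log R_n(|x|;[-1,1])\asymp-\sqrt n$. Szüsz and Turán [20] and Gonchar [9] extended the upper bound to piecewise analytic functions and to branch singularities. Stahl [18] showed that, for each $\alpha>0$,

$$\lim_{n\to\infty}e^{\pi\sqrt{\alpha n}}R_n(|x|^\alpha;[-1,1])=4^{1+\alpha/2}\left|\sin\frac{\alpha\pi}{2}\right|,\tag{1.1}$$

$$\lim_{n\to\infty}e^{2\pi\sqrt{\alpha n}}R_n(x^\alpha;[0,1])=4^{1+\alpha}|\sin\alpha\pi|.\tag{1.2}$$

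Root-exponential rates are also reached with preassigned, exponentially clustered poles, as in the work of Stenger [19] and the lightning schemes of [10, 11]. Xiang, Wu and Yang [22] analysed these schemes on sectors; see also [23]. They write the singular function as a Cauchy-type integral, pass to a logarithmic variable, apply the trapezoidal rule, and estimate its error by Poisson summation. This idea is our starting point.

Much less is known for $d\ge2$. DeVore and Yu [8] obtained algebraic rates for smoothness classes, and Telgarsky [21] treated ReLU networks. The closest work is that of Boullé, Herremans and Huybrechs [5], who clustered curves of poles along lines and algebraic curves and reported root-exponential convergence.

For $|P|^\alpha$ with a polynomial $P$, such a rate follows by substituting $P$ into a univariate approximant. However, composing $k$ univariate approximants gives only $\exp(-cn^{1/(2k)})$, and a general algebraic function is not a composition of radicals. To our knowledge, it has remained open whether Newman's rate holds for all algebraic singularities in several variables, and whether it holds along analytic curves that are not algebraic.

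The aim of this paper is to answer both questions. A function is *semialgebraic* if its graph is described by finitely many polynomial equations and inequalities. Following Kurdyka [13], $f$ is *arc-analytic* on an open set $U$ if $f\circ\gamma$ is analytic for every analytic arc $\gamma:(-1,1)\to U$. Throughout, $c$ and $C$ denote positive constants independent of the degree and the accuracy.

**Theorem 1.1.** *Let $K\subset\mathbb R^d$ be compact and semialgebraic, and let $f:K\to\mathbb R$ be continuous and semialgebraic.*

1. *It always holds that $R_n(f;K)\le Ce^{-c\sqrt n}$.*
2. *If $f$ extends to a continuous, semialgebraic and arc-analytic function on an open neighborhood of $K$, then $R_n(f;K)\le Ce^{-cn}$.*
3. *If $f$ is not arc-analytic in the interior of $K$, then $R_n(f;K)\ge e^{-C\sqrt n}$ for all large $n$.*

For example, on $[-1,1]^2$ the convergence is exactly root-exponential for $\sqrt{x^2+y^2}$. It is geometric for $\sqrt{x^4+y^4}$, although this function is not twice differentiable.

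The first assertion holds for a wider class. Denote a polysector by

$$S_{\theta,\rho}=\{z\in\mathbb C^d:\ 0<|z_k|<\rho,\ |\arg z_k|<\theta,\ 1\le k\le d\}.$$

Let $P\ne0$ be a real polynomial. We call $f:U\to\mathbb R$ *sectorial along $P$* if the following holds for every real-analytic germ $\phi:(\mathbb R^d,0)\to U$ such that $P\circ\phi$ is a monomial times a nonvanishing function: for some $N,\theta,\rho$, the restriction of $(P^Nf)\circ\phi$ to $(0,\rho)^d$ has a bounded holomorphic extension to $S_{\theta,\rho}$.

Analytic functions and $|P|^\alpha(\log|P|)^k$ are sectorial. So is a function that coincides, on each piece of a finite semialgebraic partition, with a function analytic near the closure of that piece. Sums and products of sectorial functions are sectorial along the product of the polynomials.

**Theorem 1.2.** *Let $f$ be locally Hölder continuous on an open set $U\subset\mathbb R^d$ and sectorial along some polynomial. Then $R_n(f;K)\le Ce^{-c\sqrt n}$ for every compact $K\subset U$.*

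The next theorem shows that the degree of the singular hypersurface governs the constant in the exponent. A zero of a function is called *regular* if the gradient does not vanish there.

**Theorem 1.3.** *Let $K\subset\mathbb R^d$ be compact, and let $\alpha,\alpha_1,\dots,\alpha_s$ be positive numbers that are not even integers.*

1. *Let $G_1,\dots,G_s$ be pairwise non-proportional irreducible real polynomials of degrees $m_1,\dots,m_s$, each with a regular zero in the interior of $K$. Let $B$ be analytic and nonvanishing near $K$. Then*
$$\lim_{n\to\infty}\frac1{\sqrt n}\log R_n\Big(B\prod_{j=1}^s|G_j|^{\alpha_j};K\Big)=-\pi\Big(\sum_{j=1}^s\frac{m_j}{\alpha_j}\Big)^{-1/2}.$$
2. *Let $g$ be analytic near $K$, with a regular zero $a$ in the interior of $K$. If no nonzero polynomial vanishes on $\{g=0\}$ near $a$, then*
$$\lim_{n\to\infty}\frac1{\sqrt n}\log R_n(|g|^\alpha;K)=0,\qquad\text{while}\qquad R_n(|g|^\alpha;K)\le Ce^{-cn^{1/3}}.$$

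Thus root-exponential convergence fails for a kink along any transcendental analytic curve. For the exponential curve we find the exact order.

**Theorem 1.4.** *For $K=[1,2]\times[0,8]$,*
$$\log R_n(|y-e^x|;K)\asymp-n^{2/5}(\log n)^{1/5},\qquad n\to\infty.$$

Several ideas are borrowed. The reduction of a polynomial to a monomial by Hironaka's theorem follows Atiyah [1], and the analyticity of arc-analytic semialgebraic functions after blowing up is due to Bierstone and Milman [2]. Detecting algebraicity through Lelong numbers goes back to Bombieri [4]. The auxiliary polynomial in Section 7 is Hermite's, in the form used by Mahler [14].

The paper is arranged as follows. Section 2 gives the integral representation, and Section 3 constructs and combines the lightning approximants. Section 4 transfers them through a resolution of the singular set. Section 5 shows that every good approximant has clustered poles. Theorems 1.1–1.3 are proved in Section 6, and Section 7 contains applications and the proof of Theorem 1.4.

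## 2. Integral representation on a polysector

A Cauchy integral over the boundary of a sector reproduces a function on the positive axis and vanishes on the negative axis. This allows each orthant to be treated separately.

**Theorem 2.1.** *Let $0<\theta\le\pi/4$, and let $H$ be holomorphic in $S_{2\theta,\infty}$ with*
$$|H(z)|\le\prod_{k=1}^d\min\{|z_k|,|z_k|^{-1}\}.\tag{2.1}$$
*Let $H^0=H$ on $(0,\infty)^d$ and $H^0=0$ on the rest of $\mathbb R^d$. Then, for all $x\in\mathbb R^d$,*
$$H^0(x)=\sum_{\varepsilon\in\{\pm1\}^d}\frac{\varepsilon_1\cdots\varepsilon_d}{(-2\pi i)^d}\int_{\Gamma_\varepsilon}\frac{H(\zeta)\,d\zeta_1\cdots d\zeta_d}{\prod_{k=1}^d(\zeta_k-x_k)},\tag{2.2}$$
*where $\Gamma_\varepsilon$ is the product of the outward rays $\arg\zeta_k=\varepsilon_k\theta$.*

*Proof.* For real $x_k$ we have
$$|\zeta_k-x_k|\ge|\zeta_k|\,|\sin\arg\zeta_k|,\tag{2.3}$$
so the integrals converge absolutely. For $d=1$, apply Cauchy's formula on $\{\tau<|\zeta|<1/\tau,\ |\arg\zeta|<\theta\}$. By (2.1), the two arcs contribute $\mathcal O(\tau)$ as $\tau\to0$, also when $x=0$. For $d>1$, apply the univariate formula to one variable at a time. ∎

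## 3. Principles of the lightning scheme in several variables

For a compact set $Y\subset\mathbb R^M$ and $s\in\{1,2\}$, let $\mathcal R_s(Y)$ consist of the continuous functions $F$ with $R_n(F;Y)\le Ce^{-cn^{1/s}}$. Equivalently, for each $L\ge1$ there is an approximant of degree $\mathcal O(L^s)$ with error $\mathcal O(e^{-L})$. These classes are closed under sums, products, and substitution of a fixed rational map without poles on the set concerned.

### 3.1. Exponential transformation

The substitution $\zeta_k=e^{t_k+i\varepsilon_k\theta}$ turns each integral in (2.2) into the integral over $\mathbb R^d$ of
$$\Phi(t,x)=H(\zeta)\prod_{k=1}^d\frac{\zeta_k}{\zeta_k-x_k}.$$
By (2.1) and (2.3), $\Phi$ is holomorphic in $t$ for $|\Im t_k|\le\theta/2$. Uniformly for $x\in\mathbb R^d$, it satisfies there
$$|\Phi(t,x)|\le\big(\sin\tfrac\theta2\big)^{-d}e^{-\sum_k|\Re t_k|}.\tag{3.1}$$

### 3.2. Quadrature and truncation errors

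Shifting each contour by $\pm i\theta/2$ shows that the Fourier transform of $\Phi$ in $t$ is bounded by $Ce^{-\pi\theta\sum_k|\xi_k|}$. With the step $h=\pi\theta/L$, Poisson summation gives
$$\Big|\int_{\mathbb R^d}\Phi\,dt-h^d\sum_{j\in\mathbb Z^d}\Phi(jh,x)\Big|\le C\sum_{j\ne0}e^{-L\sum_k|j_k|}=\mathcal O(e^{-L}).$$
Let $J=\lceil L/h\rceil=\mathcal O(L^2)$. By (3.1), omitting the terms with $\max_k|j_k|>J$ costs another $\mathcal O(e^{-L})$.

### 3.3. Construction of the rational functions

The remaining terms have the common denominator
$$\prod_{k=1}^d\prod_{|j|\le J}\big(x_k^2-2e^{jh}x_k\cos\theta+e^{2jh}\big),$$
which is positive on $\mathbb R^d$ and has degree $\mathcal O(L^2)$. If $H^0$ is real, taking real parts shows that $H^0\in\mathcal R_2(Y)$ for every compact $Y\subset\mathbb R^d$.

**Corollary 3.1.** *Let $F$ be bounded and holomorphic in $S_{\theta,\rho}$ and real on $(0,\rho)^d$. The function equal to $u_1\cdots u_dF(u)$ on the positive orthant, and to zero elsewhere, belongs to $\mathcal R_2([-\rho/2,\rho/2]^d)$.*

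*Proof.* We may assume $\theta\le\pi/2$. The map $u_k=\rho z_k/(1+z_k)$ sends $S_{\theta,\infty}$ into $S_{\theta,\rho}$. The function
$$H(z)=F(u)\prod_k\frac{z_k}{(1+z_k)^2}=F(u)\prod_k\frac{u_k(\rho-u_k)}{\rho^2}$$
satisfies (2.1) up to a constant factor. Substitute $z_k=u_k/(\rho-u_k)$, which has the sign of $u_k$, into the approximants of $H^0$. Then divide by $\prod_k(\rho-u_k)/\rho^2$. ∎

### 3.4. Gluing of local approximants

**Lemma 3.2.** *If every point of $Y$ has a compact relative neighborhood $Y'$ with $F\in\mathcal R_s(Y')$, then $F\in\mathcal R_s(Y)$.*

*Proof.* Cover $Y$ by finitely many balls $|y-a_j|<\rho_j$ such that $F\in\mathcal R_s(Y_j)$ on $Y_j=Y\cap\{|y-a_j|\le2\rho_j\}$. Let $p_j/q_j$ have degree $\mathcal O(L^s)$ and error $e^{-L}$ on $Y_j$. Put
$$r_j=\frac{p_jq_j}{q_j^2+e^{-L}p_j^2+\mu},\qquad w_j=\Big(\frac{2}{1+|y-a_j|^2/\rho_j^2}\Big)^{\lceil2L\rceil}.$$
For sufficiently small $\mu>0$, the error of $r_j$ on $Y_j$ is $\mathcal O(e^{-L})$. Moreover, $|r_j|\le e^{L/2}$ everywhere. On $Y$ we have $\sum_jw_j\ge1$, and $w_j\le(2/5)^{2L}$ on $Y\setminus Y_j$. Hence $\sum_jw_jr_j/\sum_jw_j$ has error $\mathcal O(e^{-L})$ on $Y$ and degree $\mathcal O(L^s)$. ∎

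Applied to Taylor polynomials, the lemma shows that every function analytic near $Y$ belongs to $\mathcal R_1(Y)$.

### 3.5. Removal of a polynomial factor

**Lemma 3.3.** *Let $K'$ be a compact neighborhood of $K\subset\mathbb R^d$, let $f$ be Hölder continuous on $K'$, and let $W\ne0$ be a polynomial. If $Wf\in\mathcal R_s(K')$, then $f\in\mathcal R_s(K)$.*

*Proof.* Let $k=\deg W$ and $\Lambda=\{0,\dots,k\}^d$. The $\ell^2(\Lambda)$ norm is a norm on the polynomials of degree at most $k$. The coefficients of top degree of $v\mapsto W(x+\tau v)$ are $\tau^k$ times those of $W$. Therefore
$$D(x):=\sum_{v\in\Lambda}W(x+\tau v)^2\ge c\tau^{2k},\qquad x\in\mathbb R^d.$$
Let $r_0$ approximate $Wf$ on $K'$. For small $\tau>0$, define
$$r(x)=\frac1{D(x)}\sum_{v\in\Lambda}W(x+\tau v)\,r_0(x+\tau v).$$
If $r_0$ were exact, $r(x)$ would be a weighted mean of the values $f(x+\tau v)$. Hence, with the Hölder exponent $\gamma$ and the Cauchy–Schwarz inequality,
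$$\|f-r\|_{C(K)}\le C\tau^\gamma+C\tau^{-k}\|Wf-r_0\|_{C(K')}.$$
Take $\tau=e^{-L/\gamma}$ and an $r_0$ with error $\tau^ke^{-L}$. The degree of $r$ is $\mathcal O(L^s)$. ∎

## 4. Resolution of the singular set

We use Hironaka's theorem [12] in the following form.

**Theorem 4.1.** *For each nonzero $P\in\mathbb R[x_1,\dots,x_d]$ there is a nonsingular irreducible real algebraic set $X\subset\mathbb R^M$ of dimension $d$ with the following properties. The projection $\varpi:X\to\mathbb R^d$ onto the first $d$ coordinates is proper and birational. Every $a\in X$ has analytic local coordinates $u_1,\dots,u_d$, vanishing at $a$ and given by polynomials on $\mathbb R^M$, in which $P\circ\varpi$ is a monomial times a nonvanishing function.*

This is the principalization of $P$ by blow-ups defined over $\mathbb R$. The real points of the resulting variety embed in $\mathbb R^M$ because real projective space is affine [3, Theorem 3.4.4]. Clearing denominators multiplies the local parameters by units and makes them polynomials.

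Write the rational inverse of $\varpi$ as $\sigma=(\sigma_1,\dots,\sigma_M)/\sigma_0$ with polynomials $\sigma_j$. If $u_k$ has degree $e$, then $A_k=\sigma_0^e\,(u_k\circ\sigma)$ is a nonzero polynomial on $\mathbb R^d$, and
$$A_k\circ\varpi=u_k\cdot(\sigma_0\circ\varpi)^e\qquad\text{on }X.\tag{4.1}$$
Indeed, this identity holds on the dense set where $\sigma_0\circ\varpi\neq0$.

**Proposition 4.2.** *Let $K'$ be a finite union of closed balls containing $K$ in its interior, and let $f$ be Hölder continuous on $K'$. Put $Y=\varpi^{-1}(K')$. If $(Wf)\circ\varpi\in\mathcal R_s(Y)$ for some polynomial $W\ne0$, then $f\in\mathcal R_s(K)$.*

*Proof.* Replacing $W$ by $\sigma_0W$, we may assume that $\sigma_0$ divides $W$. Put $F=Wf$ and $\epsilon=e^{-L}$. Substituting $\sigma$ into an approximant on $Y$ gives polynomials $p,q$ of degree $\mathcal O(L^s)$ such that
$$q\ne0\quad\text{and}\quad|F-p/q|\le\epsilon\qquad\text{on }K'\setminus\{W=0\}.$$
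To remove the possible zeros of $q$, set
$$r=\frac{pq}{q^2+\mu}=\frac pq\cdot\frac{q^2}{q^2+\mu}.$$
The set $K'\cap\{|F|\ge\epsilon\}$ is compact and avoids $\{W=0\}$. On it, $|F-r|\le2\epsilon$ if $\mu>0$ is small enough. Where $|F|<\epsilon$ and $W\ne0$, we have $|r|\le2\epsilon$. Thus $|F-r|\le3\epsilon$ on a dense subset of $K'$, and by continuity on all of $K'$. Lemma 3.3 completes the proof. ∎

The next lemma is the classical Abhyankar–Jung argument.

**Lemma 4.3.** *Let $f$ be continuous and semialgebraic on an open set $U$. There is a polynomial $P\ne0$ with the following property. Whenever $\phi:(\mathbb R^d,0)\to U$ is analytic and $P\circ\phi$ is a monomial times a nonvanishing function,*
$$(Pf)\circ\phi(u)=H(u_1^{1/\ell},\dots,u_d^{1/\ell})\tag{4.2}$$
*for small positive $u_1,\dots,u_d$, with an integer $\ell\ge1$ and $H$ holomorphic near $0$. In particular, $f$ is sectorial along $P$.*

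*Proof.* The graph of $f$ lies in the zero set of a squarefree polynomial $Q(x,y)$ of some degree $k\ge1$ in $y$. Let $P$ be the product of its leading coefficient in $y$ and the resultant of $Q$ and $\partial_yQ$. Where $P\ne0$, the equation $Q(x,y)=0$ has $k$ distinct complex roots. Their products with $P$ satisfy a monic equation with polynomial coefficients, so these products are bounded on bounded sets.

Extend $\phi$ to a small complex polydisc. The roots of $Q(\phi(u),y)$ form a $k$-sheeted covering of the complement of the coordinate hyperplanes. With $\ell=k!$, they become single-valued after the substitution $u_j=w_j^\ell$. Multiplied by $P\circ\phi$, they extend to the whole polydisc by Riemann's theorem. On the connected positive orthant, the continuous function $f\circ\phi$ follows one root. ∎

## 5. Clustering of the poles and lower bounds

We first extend Stahl's lower bounds to general Puiseux singularities.

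**Lemma 5.1.** *Let $F$ be continuous on $[-\rho,\rho]$ and given by a convergent Puiseux series on each side of $0$. If $F$ is not analytic at $0$, then $R_n(F;[-\rho,\rho])\ge e^{-C\sqrt n}$ for all large $n$.*

*Proof.* We claim that a finite identity
$$|t|^\beta=\sum_jB_j(t)F(t)^j\tag{5.1}$$
holds with $B_j$ analytic at $0$. It holds either on an interval $I=[0,\rho']$ with $\beta$ not an integer, or on $I=[-\rho',\rho']$ with $\beta$ odd.

Suppose that a fractional exponent occurs, after a reflection on the right of $0$. Write $F=H(t^{1/\ell})$ with $\ell\ge2$ minimal. Then $F$ has $\ell$ distinct conjugates over the field of real meromorphic germs in $t$. It therefore generates the extension of degree $\ell$ obtained by adjoining $t^{1/\ell}$. Clearing denominators gives (5.1) with $\beta=N+1/\ell$ for an integer $N\ge0$.

Otherwise $F=A_\pm$ for $\pm t\ge0$, where $A_\pm$ are analytic and $A_+-A_-=t^NB$ with $N\ge1$ and $B(0)\ne0$. Then
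$$2(F-A_-)/B-t^N=t^N\operatorname{sign}t.$$
Multiplying by $t$ if $N$ is even gives (5.1).

Take $\rho'$ small. In (5.1), replace the $B_j$ by Taylor polynomials of degree $n$, and $F$ by a near-best approximant. This yields
$$R_{Cn}(|t|^\beta;I)\le C\big(R_n(F;[-\rho,\rho])+e^{-cn}\big).$$
The assertion follows from (1.1) and (1.2). ∎

Next we show that the poles required by (1.1) must lie exponentially close to the singularity, even when the total degree is much larger than necessary. In the rest of this section, $\alpha>0$ is not an even integer, and we fix
$$0<\eta<\frac1{2\alpha},\qquad0<\kappa<\frac{(1-2\alpha\eta)^2}{\pi^2\alpha}.\tag{5.2}$$

**Lemma 5.2.** *Let $A$ and $B$ be holomorphic in $|t|<\rho$ and real on the real axis, with $|A|,|B|,|1/B|\le M$. Let $r$ be a real rational function of degree $n\le L^{5/2}$ such that*
$$\big|A(t)+B(t)|t|^\alpha-r(t)\big|\le e^{-L},\qquad-\rho<t<\rho.$$
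*If $L\ge L_0(\alpha,\eta,\kappa,\rho,M)$, then $r$ has at least $\kappa L^2$ poles in $|t|<e^{-\eta L}$, counted with multiplicity.*

*Proof.* Put $\delta=e^{-\eta L}$, and write $r=p/q$ in lowest terms. Choose $\varrho\in[\delta/2,\delta)$ at distance at least $\delta/(4n+4)$ from the moduli of all the poles.

Let $|\zeta|=\varrho$ and $t\in[-\delta,\delta]$. Each pole $\xi$ satisfies $|t-\xi|\le(8n+9)|\zeta-\xi|$, so that $|q(t)|\le(8n+9)^n|q(\zeta)|$. Bernstein's inequality gives
$$|p(\zeta)|\le3^n\max_{[-\delta,\delta]}|p|\le C\,3^n\max_{[-\delta,\delta]}|q|.$$
Consequently, for large $L$, the function $\tilde r=(r-A)/B$ is bounded by $\exp(L^{8/3})$ on this circle.

Let $k$ be the number of poles inside the circle. Write $\tilde r=r_1+r_2$, where $r_1$ is the sum of the principal parts at these poles. Then $r_1$ is real and rational of degree $k$, and $r_2$ is the Cauchy integral of $\tilde r$ over the circle. On $[-\delta^2,\delta^2]$, the Taylor polynomial of $r_2$ of degree $j=\lceil L^{7/4}\rceil$ has error at most
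$$2\exp(L^{8/3})(2\delta)^j\le e^{-L}.$$
Hence $R_{k+j}(|t|^\alpha;[-\delta^2,\delta^2])\le(M+1)e^{-L}$. By scaling and (1.1),
$$\pi\sqrt{\alpha(k+j)}\ge(1-2\alpha\eta)L-\mathcal O(1).$$
Since $j=o(L^2)$, the lemma follows from (5.2). ∎

Call an interior point $a$ of $K$ a *regular branch point of order $\alpha$* if $f=A+B|g|^\alpha$ near $a$, where $A,B,g$ are analytic, $B(a)\ne0$, and $a$ is a regular zero of $g$. We normalize denominators by $\max_{z\in\mathbb C^d,\,|z|\le1}|q(z)|=1$. If $\deg q\le n$, it follows that
$$|q(z)|\le\max\{1,|z|\}^n.\tag{5.3}$$

**Lemma 5.3.** *A regular branch point $a$ has a connected neighborhood $\Sigma$ in $\{g=0\}$, independent of $\eta$ and $\kappa$, with the following property. If $L$ is large, $\deg p,\deg q\le n\le L^{5/2}$ and $\|f-p/q\|_{C(K)}\le e^{-L}$, then $\kappa L^2\le n$ and*
$$\max_{z\in\mathbb C^d,\ |z-b|\le\tau}\log|q(z)|\le Cn+\kappa L^2\log\tau,\qquad b\in\Sigma,\quad e^{-\eta L}\le\tau\le\tfrac14.\tag{5.4}$$

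*Proof.* Choose a small $\Sigma$ and a real cube $V$ in the unit ball such that $\nabla g(b)\cdot v\ge c$ for $b\in\Sigma$ and $v\in V$. Then $t\mapsto f(b+tv)$ has the form required in Lemma 5.2, with uniform $\rho$ and $M$. So the nonzero polynomial $t\mapsto q(b+tv)$ has at least $\kappa L^2$ zeros in $|t|<\tau$. In particular, $\kappa L^2\le n$.

By (5.3), this polynomial is bounded by $C^n$ in the unit disc. The Blaschke factor of each of these zeros has modulus at most $3\tau$ at $t=\tau$. Thus
$$|q(b+\tau v)|\le C^n(3\tau)^{\kappa L^2},\qquad v\in V.$$
Now apply Bernstein's inequality to the polynomial $v\mapsto q(b+\tau v)$, one variable at a time. It extends this bound from $V$ to the complex unit ball at the cost of another factor $C^n$. ∎

## 6. Proofs of Theorems 1.1–1.3

**Proof of Theorem 1.2.** Let $f$ be sectorial along $P$. Take $X$ from Theorem 4.1, and take $K'\subset U$ and $Y$ as in Proposition 4.2.

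For $a\in Y$, apply the definition of a sectorial function to $\phi=\varpi\circ u^{-1}$ and to its compositions with coordinate reflections. Summing Corollary 3.1 over the $2^d$ orthants shows that, for large $N$,
$$u_1\cdots u_d\cdot(P^Nf)\circ\varpi\in\mathcal R_2(Y_a)\tag{6.1}$$
on a compact neighborhood $Y_a$ of $a$ in $Y$.

Select finitely many of these neighborhoods whose interiors cover $Y$, and use a common $N$. Let $W$ be $P^N$ times the product of the polynomials $A_k$ in (4.1) for all the selected charts. On each selected $Y_a$, the function $(Wf)\circ\varpi$ is a polynomial multiple of the function in (6.1). By Lemma 3.2 it belongs to $\mathcal R_2(Y)$. Proposition 4.2 gives $f\in\mathcal R_2(K)$. ∎

**Proof of Theorem 1.1.** A continuous semialgebraic function on $K$ has a continuous semialgebraic extension to $\mathbb R^d$ [3, Proposition 2.6.9]. Such functions are locally Hölder continuous by the Łojasiewicz inequality [3, Corollary 2.6.7]. Lemma 4.3 and Theorem 1.2 prove part 1.

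For part 2, take $P$ from Lemma 4.3 and resolve it. In a chart, $F=(Pf)\circ\varpi\circ u^{-1}$ is given on each orthant by a convergent power series in $|u_1|^{1/\ell},\dots,|u_d|^{1/\ell}$.

Fix nonzero values of all variables except $u_k$. By arc-analyticity, $F$ is analytic in $u_k$ at $0$. Uniqueness of Puiseux expansions shows that no fractional power of $|u_k|$ occurs. It also shows that the series on two orthants adjacent across $u_k=0$ agree. Hence a single convergent power series in $u$ represents $F$. Its partial sums converge geometrically near the origin, so $(Pf)\circ\varpi\in\mathcal R_1(Y)$ by Lemma 3.2. Proposition 4.2 gives $f\in\mathcal R_1(K)$.

For part 3, let $\gamma$ be an analytic arc in the interior of $K$ such that $f\circ\gamma$ is not analytic at $0$. Its graph is a semianalytic plane curve, so $f\circ\gamma$ has a convergent Puiseux expansion on each side of $0$. Since it is not analytic, there is an $N$ such that no polynomial equals $f\circ\gamma+\mathcal O(|t|^N)$.

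Let $\gamma_1$ be a Taylor polynomial of $\gamma$ of sufficiently high degree $k$. Hölder continuity gives $f\circ\gamma_1-f\circ\gamma=\mathcal O(|t|^N)$, so $f\circ\gamma_1$ is not analytic at $0$ either. For small $\rho$,
$$R_n(f;K)\ge R_{kn}(f\circ\gamma_1;[-\rho,\rho]),$$
and Lemma 5.1 applies. ∎

For Theorem 1.3 we need the following result; see also [7, Chapter III, §8].

**Theorem 6.1 (Siu [17]).** *Let $T$ be a closed positive $(1,1)$-current of mass one on $\mathbb{CP}^d$. For $\nu>0$, the set $E_\nu$ of points with Lelong number at least $\nu$ is a proper algebraic subset. If $H_j\subset E_{\nu_j}$ are distinct irreducible hypersurfaces, then $T\ge\sum_j\nu_j[H_j]$, and hence $\sum_j\nu_j\deg H_j\le1$.*

**Proof of Theorem 1.3.** We begin with the upper bounds. By (1.1), $|t|^{\alpha_j}$ is approximated within $e^{-L}$ on any fixed interval with degree $(1+o(1))L^2/(\pi^2\alpha_j)$. Substitute $G_j$ for $t$, and multiply these approximants together with an approximant of $B$ of degree $\mathcal O(L)$. The product has error $\mathcal O(e^{-L})$ and degree
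$$(1+o(1))\frac{L^2}{\pi^2}\sum_j\frac{m_j}{\alpha_j}.$$
This is the upper bound in part 1. In part 2, approximate $g$ within $e^{-CL}$ with degree $\mathcal O(L)$, and substitute the result into an approximant of $|t|^\alpha$. The degree is $\mathcal O(L^3)$.

For the lower bounds, let $f$ have regular branch points of orders $\alpha_j$, with the sets $\Sigma_j$ of Lemma 5.3. Suppose that
$$\liminf_{n\to\infty}n^{-1/2}\log R_n(f;K)<-\lambda<0.\tag{6.2}$$
Along a subsequence there are approximants $p_n/q_n$ with error at most $e^{-L}$, where $L=\lambda\sqrt n$.

The plurisubharmonic functions $n^{-1}\log|q_n|$ have maximum $0$ on the unit ball, and by (5.3) they are at most $\log^+|z|$. A further subsequence therefore converges in $L^1_{\rm loc}$ to a plurisubharmonic function $\psi\not\equiv-\infty$ with $\psi\le\log^+|z|$. Its current $dd^c\psi$ extends to a closed positive current $T$ of mass one on $\mathbb{CP}^d$.

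By (5.4), for $b\in\Sigma_j$ and every $0<\tau\le1/4$,
$$\psi(z)\le C+\kappa\lambda^2\log\tau,\qquad|z-b|<\tau.$$
Letting $\eta\to0$ and $\kappa\to1/(\pi^2\alpha_j)$, we obtain
$$\Sigma_j\subset E_{\nu_j},\qquad\nu_j=\frac{\lambda^2}{\pi^2\alpha_j}.\tag{6.3}$$

In part 2, the inclusion (6.3) and Theorem 6.1 would put $\{g=0\}$ near $a$ inside an algebraic hypersurface. So (6.2) fails for every $\lambda>0$, and the limit is zero.

In part 1, consider a connected piece of $\{G_j=0\}$ around a regular zero. It is a real-analytic manifold of dimension $d-1$, so its complex Zariski closure is an irreducible hypersurface invariant under conjugation. This hypersurface is defined by a real factor of $G_j$, and thus equals $H_j=\{G_j=0\}$.

In particular, the other polynomials $G_i$ do not vanish identically on the piece. It therefore contains a regular branch point of $f$ of order $\alpha_j$. By (6.3), $H_j\subset E_{\nu_j}$, and Theorem 6.1 gives
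$$\lambda^2\sum_j\frac{m_j}{\alpha_j}\le\pi^2.$$
This is the matching lower bound. ∎

**Remark 6.2.** Restriction to real lines does not reveal the constant in Theorem 1.3. On a small square about $(1,1)$, the curve $y=x^m$, $m\ge2$, meets each real line at most twice. Nevertheless, the error for $|y-x^m|$ on that square is $\exp\big(-(\pi+o(1))\sqrt{n/m}\big)$.

## 7. Applications

### 7.1. Eigenvalues, distances and optimal values

By the Tarski–Seidenberg theorem, the following continuous functions are semialgebraic:

- the ordered eigenvalues of a real symmetric matrix;
- the distance to a nonempty semialgebraic set;
- $\min_{w\in Z}P(x,w)$, for a polynomial $P$ and a nonempty compact semialgebraic set $Z$;
- the function computed by a fixed ReLU network of any depth.

Theorem 1.1 approximates each of them within $\epsilon$ on any compact set with degree $\mathcal O(\log^2(1/\epsilon))$. The implied constant depends on the function and the set. For the largest eigenvalue of matrices of size at least two, on a ball about the origin, this order is exact, since the function restricts to $|t|$ on a line.

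### 7.2. The exponential curve

We finally prove Theorem 1.4. Write $g=y-e^x$ and $f=|g|$.

**Proof of the upper bound.** We construct a polynomial of low degree that detects the sign of $g$ very close to the curve. Let $m$ be large and even, and put
$$L=\tfrac12m^2\log m,\qquad N=m(m+1),\qquad Q(t)=\prod_{j=0}^m(t-j)^m.$$
The residue of $e^{tx}/Q(t)$ at $t=j$ is $A_j(x)e^{jx}$, where $A_j$ is a real polynomial of degree less than $m$. Define
$$G(x,y)=-\sum_{j=0}^mA_j(x)y^j,\qquad\Lambda_l(x)=\sum_{j<l}A_j(x)e^{jx}.$$
Then $\deg G<2m$. With $w=ye^{-x}$, summation by parts gives
$$G=(w-1)\sum_{l=1}^m\Lambda_l(x)w^{l-1}-\Lambda_{m+1}(x)w^m.\tag{7.1}$$

For $x>0$ and $1\le l\le m$, the residue theorem yields
$$\Lambda_l(x)=\frac1{2\pi i}\int_{\Re t=l-1/2}\frac{e^{tx}}{Q(t)}\,dt.$$
On this line, $1/(t-j)$ for $j<l$ is the bilateral Laplace transform of $e^{jx}\mathbf 1_{x>0}$. Likewise, $1/(j-t)$ for $j\ge l$ is the transform of $e^{jx}\mathbf 1_{x<0}$. Since $m$ is even, $\Lambda_l$ is a convolution of nonnegative functions. Hence $\Lambda_l\ge0$.

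In particular, $\Lambda_1$ is the convolution of $x_+^{m-1}/(m-1)!$ with a nonnegative function of integral $(m!)^{-m}$ supported in $(-\infty,0]$. On the other hand, $\Lambda_{m+1}$ is a divided difference of $t\mapsto e^{tx}$ of order $N-1$ with nodes in $[0,m]$. So, for $1\le x\le2$,
$$\Lambda_1\ge(m!)^{-m-1}\ge e^{-(2+o(1))L},\qquad|\Lambda_{m+1}|\le\frac{2^Ne^{2m}}{(N-1)!}=e^{-(4+o(1))L}.$$
On $K$ we have $0\le w<3$ and $|w-1|\ge e^{-2}|g|$. It follows from (7.1) that, for large $m$,
$$\operatorname{sign}G=\operatorname{sign}g\quad\text{and}\quad|G|\ge e^{-4L}\qquad\text{wherever }|g|\ge e^{-L}.$$
Estimating the residues on circles of radius $1/2$ also gives $|G|\le e^{\mathcal O(m^2)}\le e^L$ on $K$.

Let $r$ have degree $\mathcal O(L^2)$ and approximate $|t|$ on $[-1,1]$ within $\epsilon=e^{-6L}$. The function $S(t)=t/(r(t)+2\epsilon)$ is bounded by $1$ on $[-1,1]$. It differs from $\operatorname{sign}t$ by at most $3e^{-L}$ when $|t|\ge e^{-5L}$.

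Let $\tilde g$ be a polynomial of degree $\mathcal O(L)$ within $e^{-L}$ of $g$. Then $\tilde g\,S(e^{-L}G)$ approximates $|g|$ on $K$ with error $\mathcal O(e^{-L})$. Its degree is $\mathcal O(mL^2)=\mathcal O(m^5\log^2m)$. Choosing $m\asymp n^{1/5}(\log n)^{-2/5}$ gives
$$\log R_n(f;K)\le-cn^{2/5}(\log n)^{1/5}.$$

**Proof of the lower bound.** We use two known results.

(a) The Ohsawa–Takegoshi theorem [16], applied once in each variable, gives the following. If $\varphi$ is plurisubharmonic on $\mathbb C^2$, $|z_0|\le1$ and $\varphi(z_0)=0$, then some entire function $\Pi$ satisfies
$$\Pi(z_0)=1,\qquad\int_{\mathbb C^2}|\Pi|^2e^{-\varphi}(1+|z|^2)^{-4}\,dV\le C,$$
with an absolute constant $C$.

(b) Coman and Poletsky [6] proved that every polynomial $\Pi$ of degree at most $m$, where $m\ge2$, satisfies
$$\max_{|z_1|,|z_2|\le1}|\Pi|\le e^{Cm^2\log m}\max_{|x|\le1}|\Pi(x,e^x)|.$$

Choose $p/q$ of degree at most $n$ with error at most $2R_n(f;K)=:e^{-L}$. Then $L\to\infty$ as $n\to\infty$. If $n>L^{5/2}$, the required bound on $L$ already holds.

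Otherwise apply Lemma 5.3 with $\alpha=1$ on an arc $\Sigma=\{(x,e^x):x\in I\}$, where $I\subset(1,2)$ is an interval. Put
$$k=\kappa L^2\le n,\qquad m=4+3n/k,\qquad\varphi=\frac6k\log|q|.$$
Choose $|z_0|\le1$ with $|q(z_0)|=1$, and take $\Pi$ from (a). The mean value inequality gives, for $0<\tau\le1$,
$$|\Pi(z)|^2\le C\tau^{-4}(1+|z|)^8\max_{|\zeta-z|\le\tau}e^{\varphi(\zeta)}.$$
With $\tau=1$ and (5.3), we get $|\Pi(z)|\le C(1+|z|)^m$. Thus $\Pi$ is a polynomial of degree at most $m$. With $\tau=e^{-\eta L}$ and (5.4), we get $|\Pi|\le e^{Cm-\eta L}$ on $\Sigma$.

Apply the two-constants theorem to $\Pi(x,e^x)$ in the disc $|x|<3$ slit along $\overline I$. It gives
$$\max_{|x|\le1}|\Pi(x,e^x)|\le e^{Cm-cL}.$$
Since $\Pi(z_0)=1$, result (b) implies $L\le Cm^2\log m$. Finally, $m\le Cn/L^2$, so $L^5\le Cn^2\log n$. This completes the proof of Theorem 1.4. ∎

**Remark 7.1.** We have not determined the best constant in the exponent for a general semialgebraic function. Nor have we found the exact order for a general transcendental hypersurface. Theorem 1.3 places the latter between $e^{-cn^{1/3}}$ and $e^{-o(\sqrt n)}$.

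## References

1. M. F. Atiyah, *Resolution of singularities and division of distributions*, Comm. Pure Appl. Math. 23 (1970), 145–150.
2. E. Bierstone and P. D. Milman, *Arc-analytic functions*, Invent. Math. 101 (1990), 411–424.
3. J. Bochnak, M. Coste and M.-F. Roy, *Real Algebraic Geometry*, Springer, 1998.
4. E. Bombieri, *Algebraic values of meromorphic maps*, Invent. Math. 10 (1970), 267–287.
5. N. Boullé, A. Herremans and D. Huybrechs, *Multivariate rational approximation of functions with curves of singularities*, SIAM J. Sci. Comput. 46 (2024).
6. D. Coman and E. A. Poletsky, *Bernstein–Walsh inequalities and the exponential curve in $\mathbb C^2$*, Proc. Amer. Math. Soc. 131 (2003), 879–887.
7. J.-P. Demailly, *Complex Analytic and Differential Geometry*, online book, 2012.
8. R. A. DeVore and X. M. Yu, *Multivariate rational approximation*, Trans. Amer. Math. Soc. 293 (1986), 161–169.
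9. A. A. Gonchar, *On the rapidity of rational approximation of continuous functions with characteristic singularities*, Math. USSR-Sb. 2 (1967), 561–568.
10. A. Gopal and L. N. Trefethen, *Solving Laplace problems with corner singularities via rational functions*, SIAM J. Numer. Anal. 57 (2019), 2074–2094.
11. A. Herremans, D. Huybrechs and L. N. Trefethen, *Resolution of singularities by rational functions*, SIAM J. Numer. Anal. 61 (2023), 2580–2600.
12. H. Hironaka, *Resolution of singularities of an algebraic variety over a field of characteristic zero I, II*, Ann. of Math. 79 (1964), 109–326.
13. K. Kurdyka, *Ensembles semi-algébriques symétriques par arcs*, Math. Ann. 282 (1988), 445–462.
14. K. Mahler, *Zur Approximation der Exponentialfunktion und des Logarithmus I*, J. Reine Angew. Math. 166 (1932), 118–136.
15. D. J. Newman, *Rational approximation to $|x|$*, Michigan Math. J. 11 (1964), 11–14.
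16. T. Ohsawa and K. Takegoshi, *On the extension of $L^2$ holomorphic functions*, Math. Z. 195 (1987), 197–204.
17. Y.-T. Siu, *Analyticity of sets associated to Lelong numbers and the extension of closed positive currents*, Invent. Math. 27 (1974), 53–156.
18. H. Stahl, *Best uniform rational approximation of $x^\alpha$ on $[0,1]$*, Acta Math. 190 (2003), 241–306.
19. F. Stenger, *Explicit, nearly optimal, linear rational approximation with preassigned poles*, Math. Comp. 47 (1986), 225–252.
20. P. Szüsz and P. Turán, *On the constructive theory of functions II, III*, Studia Sci. Math. Hungar. 1 (1966).
21. M. Telgarsky, *Neural networks and rational functions*, Proc. 34th International Conference on Machine Learning, 2017.
22. S. Xiang, Y. Wu and S. Yang, *Exact convergence rates of lightning plus polynomial approximation for branch singularities with uniform exponentially clustered poles*, arXiv:2504.16756.
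23. S. Xiang, J. Xiang, S. Yang and Y. Zhong, *Lightning plus polynomial approximation: optimal root-exponential convergence for singular functions in corner domains*, arXiv:2605.30796.
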